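# The Cheng–Yau conjecture in dimension two and for domains of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D\subset\mathbb C^n$ be a smoothly bounded pseudoconvex domain whose Bergman metric is Kähler–Einstein. We prove that $D$ is biholomorphic to the ball if $n=2$, with no assumption on the type of the boundary. We prove the same in every dimension if $D$ is of finite D'Angelo type.

## 1. Introduction

Throughout, $D=\{\rho<0\}\subset\mathbb C^n$, $n\ge2$, is a bounded pseudoconvex domain with $C^\infty$ boundary $M$. We write $S\subset M$ for the set of strongly pseudoconvex points, and $W=M\setminus S$. The Cheng–Yau conjecture states that if the Bergman metric of $D$ is Kähler–Einstein, then $D$ is biholomorphic to the ball.

**Previous results.** The conjecture is known for:

- strongly pseudoconvex domains (Fu–Wong [FW] and Nemirovski–Shafikov [NS] for $n=2$, Huang–Xiao [HX] in general);
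- domains of finite type in $\mathbb C^2$ (Savale–Xiao [SX]);
- domains with real analytic boundary, and $h$-extendible domains such as convex domains of finite type (Hsiao–Huang–Li [HHL]);
- Reinhardt domains (Yuan [Y]).

The Einstein condition is also known to exclude two kinds of points of $W$: $h$-extendible points [HHL], and certain rotationally symmetric, exponentially flat points (Jaiswal [J]).

**New results.** We show that either of the two hypotheses of the Savale–Xiao theorem can be dropped.

**Theorem A.** *If $n=2$ and the Bergman metric of $D$ is Kähler–Einstein, then $D$ is biholomorphic to the ball.*

**Theorem B.** *Let $n\geq 2$ and suppose the Bergman metric of $D$ is Kähler–Einstein. Then every boundary point of finite D'Angelo type is strongly pseudoconvex. In particular, if $D$ is of finite type, it is biholomorphic to the ball.*

Theorem A settles the conjecture in dimension two. For smoothly bounded domains, Theorem B contains the results of [SX] and [HHL] listed above. By Ebenfelt–Ganguly [EG, Theorem 1.1], "Kähler–Einstein" may be replaced in both theorems by "of constant scalar curvature" or "extremal". We do not settle the remaining case, in which $n\ge3$ and $M$ has points of infinite type.

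**Known facts that we use.** Let $K_D$ be the Bergman kernel on the diagonal. The function $B_D=\det(\partial_a\partial_{\bar b}\log K_D)/K_D$ is biholomorphically invariant. If the Bergman metric of $D$ is Kähler–Einstein, the following hold.

- **(E1)** $B_D\equiv c_n:=(n+1)^n\pi^n/n!$, the value for the ball [SX, Proposition 3].
- **(E2)** $S$ is *spherical*, that is, locally CR diffeomorphic to the sphere. This is the local content of [FW] and [HX], combined with Engliš's localization of the kernel [En]. It appears in this form in [HHL].
- **(E3)** If $W=\emptyset$, then $D$ is biholomorphic to the ball [FW, NS, HX].

Write $\mathbb B_R$ for the ball of radius $R$ about the origin. Call a domain $\Omega\subset\mathbb C^n$ a **limit of $D$** if the following holds: for every $R$ and all compact sets $E\subset\mathbb B_R\cap\Omega$ and $E'\subset\mathbb B_R\setminus\overline\Omega$, there is an injective holomorphic map $\Psi:\mathbb B_R\to\mathbb C^n$ with $\Psi(E)\subset D$ and $\Psi(E')\cap D=\emptyset$.

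In coordinates $(\zeta,\omega)=(\zeta_1,\zeta',\omega)$, put
$$\Omega_l=\{\operatorname{Re}\omega>|\zeta_1|^{2l}+|\zeta'|^2\}\quad(l=2,3,\dots).$$
For $n=2$, put also $\Omega_\infty=\{\operatorname{Re}\zeta>0,\ \operatorname{Re}\omega>0\}$.

**Proposition 1.** *If $B_D\equiv c_n$, then no $\Omega_l$, $2\le l\le\infty$, is a limit of $D$.*

**Theorem C.** *Suppose that $S$ is spherical.*

*(a) If $n=2$ and $W\ne\emptyset$, then some $\Omega_l$ with $2\le l\le\infty$ is a limit of $D$.*

*(b) If $W$ contains a point of finite D'Angelo type, then some $\Omega_l$ with $2\le l<\infty$ is a limit of $D$.*

Theorems A and B follow at once from these two statements and (E1)–(E3).

The proof of (a) rests on an approximate version of a first integral of Calabi's extremal metric equation, combined with a rescaling of Zalcman type. The proof of (b) follows the plan of [HHL]: map $M$ to the sphere and find a simple branch point. There the map comes from real analyticity. Here we construct it as a formal power series.

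## 2. Proof of Proposition 1

We first record three immediate properties of limits.

1. A complex affine image of a limit is a limit.
2. Suppose each $\Omega^j$ is a limit. If every compact subset of $\Omega$ eventually lies in $\Omega^j$, and every compact set disjoint from $\overline\Omega$ eventually misses $\overline{\Omega^j}$, then $\Omega$ is a limit.
3. Suppose that on each $\mathbb B_R$ there are injective holomorphic maps $\Psi_j$ and numbers $\delta_j>0$ with $\delta_j^{-1}\rho\circ\Psi_j\to P(\zeta)-\operatorname{Re}\omega$ uniformly. Then $\{\operatorname{Re}\omega>P\}$ is a limit.

We use the Donnelly–Fefferman estimate [DF] in the following form (see [Bł]). Let $v<0$ be smooth and plurisubharmonic on $D$, and let $\psi=-\log(-v)$. If $h\,\bar\partial\psi$ is $\bar\partial$-closed, then $\bar\partial u=h\,\bar\partial\psi$ has a solution with $\|u\|_{L^2}\le C\|h\|_{L^2}$, where $C$ is an absolute constant.

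Suppose that $\Omega=\Omega_l$ is a limit. Choose $\Psi_j:\mathbb B_j\to\mathbb C^n$ so that $D_j=\Psi_j^{-1}(D)$ eventually contains each compact subset of $\Omega$ and eventually misses each compact set disjoint from $\overline\Omega$. Put $K_j=|\det\Psi_j'|^2K_D\circ\Psi_j$. Monotonicity of the kernel and exhaustion of $\Omega$ give $\limsup K_j\le K_\Omega$.

For the reverse inequality, fix $x\in\Omega$ and a function $f\in L^2(\Omega)$ holomorphic near $\overline\Omega$. Such functions suffice to compute $K_\Omega(x)=\sup|f(x)|^2/\|f\|^2$, because arbitrarily small translations map $\overline\Omega$ into $\Omega$.

Let $v=-\log|\omega+3|$ if $l<\infty$, and $v=-\log|(\omega+3)(\zeta+3)|$ if $l=\infty$. Then $v$ is negative and pluriharmonic near $\overline\Omega$, and tends to $-\infty$ at infinity in $\overline\Omega$. Fix a large $A>-v(x)$. Choose $R$ with $v<-A^2-2$ on $\overline\Omega\setminus\mathbb B_{R-1}$.

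For large $j$, use $\Psi_j$ to transport a regularized maximum of $v$ and $-A^2-1$ from $D_j\cap\mathbb B_R$ to $D$. Extend it by the constant $-A^2-1$. This gives a smooth negative plurisubharmonic function $v_j$ on $D$. Set
$$\chi=\theta\big(\log(-v_j)/\log A\big),\qquad f_j=(f/\det\Psi_j')\circ\Psi_j^{-1},$$
where $0\le\theta\le1$ is a fixed smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then $\chi f_j$ extends smoothly by zero to $D$.

The estimate gives $u_j$ with $\bar\partial u_j=f_j\bar\partial\chi$ and $\limsup\|u_j\|\le C\|f\|/\log A$. The function $(u_j\circ\Psi_j)\det\Psi_j'$ is holomorphic on a fixed ball about $x$, so its value at $x$ is $O(1/\log A)$. Test $K_D$ with $\chi f_j-u_j$ and let $A\to\infty$. This gives $\liminf K_j(x)\ge|f(x)|^2/\|f\|^2$.

Thus $K_j\to K_\Omega$. By Montel's theorem applied to the off-diagonal kernels, all derivatives converge as well. Hence $B_\Omega\equiv c_n$.

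A Cayley transform maps $\Omega$ onto a bounded complete Reinhardt domain $G$, which is either $\{|Z_1|^{2l}+|Z_2|^2+\dots+|Z_n|^2<1\}$ or the bidisc. Rescale the coordinates so that $G$ has the volume $V$ of the unit ball and the numbers $m_a=\int_G|Z_a|^2$ are equal. Since $K_G=1/V+\sum|Z_a|^2/m_a+O(|Z|^4)$,
$$B_G(0)=n^nV^{n+1}\Big(\int_G|Z|^2\Big)^{-n}.$$
Up to null sets, the ball is the unique minimizer of $\int|Z|^2$ among sets of volume $V$. So $B_G(0)<c_n$, a contradiction. ∎

## 3. Dimension two: proof of Theorem C(a)

We assume that no $\Omega_l$ with $2\le l<\infty$ is a limit of $D$, and we show that $\Omega_\infty$ is one.

### 3.1. Setup

Let $q$ be a point of $W$ farthest from the origin. After a unitary affine change of coordinates, $q=0$ and locally
$$\rho=\varphi(z,\operatorname{Re}w)-\operatorname{Im}w.$$
We use $(z,t)$, $t=\operatorname{Re}w$, as coordinates on $M$. We work in a small neighbourhood $U\subset M$ of $q$, relatively compact in this chart. Put
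$$T=\partial_t,\quad L=\partial_z+\beta T,\quad \beta=\frac{i\varphi_z}{1-i\varphi_t},\quad \alpha=T\beta,\quad c=Tw=1+i\varphi_t .$$
Then $\bar Lz=\bar Lw=0$, and
$$[L,\bar L]=-2i\lambda T,\quad [T,L]=\alpha T,\quad \bar Lc=-\bar\alpha c,\quad \bar L\alpha-L\bar\alpha=2iT\lambda. \tag{1}$$
Here $\lambda\ge0$ is smooth and vanishes exactly on $W$. On $S$ put $\sigma=\log\lambda$. A path is *horizontal* if it is tangent to the span of $\operatorname{Re}L$ and $\operatorname{Im}L$. Its length is $\int|dz|$.

**Lemma 2.** *There is a smooth horizontal path $\gamma:[0,1]\to U$ with $\gamma([0,1))\subset S$ and $\gamma(1)\in W$.*

*Proof.* Otherwise the integral curves of $\operatorname{Re}L$ and $\operatorname{Im}L$ through $q$ stay in $W$ for short times. The squared distance $\phi$ to the old origin then satisfies $(L\bar L+\bar LL)\phi(q)\le0$. But $[L,\bar L]$ vanishes at $q$, so this quantity equals $2(|Lz|^2+|Lw|^2)>0$. ∎

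### 3.2. The equation of sphericity

On $U\cap S$ define
$$p=L\sigma+2L\log c+\alpha,\qquad k=\lambda^{-1}\bar Lp,\qquad v=\lambda^{-1}(\bar L+\bar\alpha)k,$$
$$I=\lambda^{-1}(L+\alpha)(\lambda v)-\tfrac12k^2 .$$

**Lemma 3.** *We have*
$$\bar L(c^{-2}v)=0,\qquad \bar L(c^{-2}I)=2i\lambda\,T(c^{-2}v),\qquad \operatorname{Im}k=4T\log|\lambda c|. \tag{2}$$

*Proof.* The first identity expresses the classical fact that the differential equation of the Segre family of a spherical hypersurface is cubic in the slope. We derive it directly.

Let $F$ be a local CR diffeomorphism to the sphere, extended holomorphically to the side of $D$. Put $f=(1,F)$ and $\xi=Lw$. Then $\langle f,f\rangle=0$ on $M$ for a nondegenerate Hermitian form. Applying $L$ twice shows that $f$, $Lf$ and $L^2f$ lie in the plane $f^\perp$. Therefore
$$0=\det\big(f,\ f_z+\xi f_w,\ f_{zz}+2\xi f_{zw}+\xi^2f_{ww}+(L\xi)f_w\big).$$
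Since $\det(f,f_z,f_w)\ne0$, the function $L\xi$ is a polynomial of degree at most three in $\xi$ with CR coefficients.

By (1), $\bar L\xi=2i\lambda c$. So $\mathsf D=(2i\lambda c)^{-1}\bar L$ satisfies $\mathsf D\xi=1$, and hence $\mathsf D^4(L\xi)=0$. Also
$$\bar LL\xi=2iL(\lambda c)+2i\lambda T\xi,\qquad T\xi=Lc+\alpha c.$$
Thus $\mathsf D(L\xi)=p$, $\mathsf Dp=k/(2ic)$ and $\mathsf D^2p=v/(2ic)^2$. This proves the first identity.

Put $V=c^{-2}v$. Then $c^{-2}I=LV+pV-\frac12(k/c)^2$. Apply $\bar L$, using $\bar LV=0$, $\bar Lp=\lambda k$ and $\bar L(k/c)=\lambda cV$. Only $[\bar L,L]V=2i\lambda TV$ survives, which is the second identity.

Finally,
$$\bar Lp=\bar LL\sigma-2L\bar\alpha+4i\lambda T\log c+\bar L\alpha .$$
By (1), $\operatorname{Im}\bar LL\sigma=\operatorname{Im}\bar L\alpha=T\lambda$. This gives the third identity. ∎

### 3.3. Rescaling

Write $e_x(\zeta)=\exp(\zeta L+\bar\zeta\bar L)x$. For $x\in U$ and small $r>0$, use the coordinates $(\zeta,s)\mapsto e_{x+(0,s)}(r\zeta)$ on $M$. In these coordinates $z=z(x)+r\zeta$, and $T=\kappa\partial_s$ with $\kappa=1+O(r|\zeta|)$. Moreover
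$$rL=\partial_\zeta+b\,\partial_s,\qquad b(\zeta,s)=2ir^2\bar\zeta\int_0^1\theta\,(\kappa\lambda)(\theta\zeta,s)\,d\theta. \tag{3}$$
Indeed, the radial lines are horizontal, so $b=i\bar\zeta B$ with $B$ real. The first identity in (1) becomes $2B+|\zeta|\,\partial B/\partial|\zeta|=2r^2\kappa\lambda$, which integrates to (3).

**Lemma 4.** *Fix $R$. Let $r,\eta>0$ be small, and suppose $\lambda(e_x(r\zeta))\le C\eta$ for $|\zeta|\le R$. Put $s=\sqrt\eta\,\tau$, so that $rL=\partial_\zeta+\tilde b\,\partial_\tau$ and $T=\kappa\eta^{-1/2}\partial_\tau$. On the box $|\zeta|\le R$, $|\tau|\le1$, every $(\zeta,\tau)$-derivative of $\lambda$ is $O(\eta^{1-\epsilon})$ and every such derivative of $\tilde b$ is $O(\eta^{1/2-\epsilon})$. This holds for each $\epsilon>0$ and each order $\ge 0$, uniformly in $x$ and $r$.*

*Proof.* The square root of a nonnegative $C^2$ function is locally Lipschitz, so $\lambda=O(\eta)$ on the box. All derivatives of $\lambda$ and $\kappa$ are $O(1)$ there. The interpolation inequality $\|\lambda\|_{C^\nu}\le C\|\lambda\|_{C^0}^{1-\nu/N}\|\lambda\|_{C^N}^{\nu/N}$, with $N$ large, gives the first claim. The second follows from (3). ∎

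Now take sequences $x_j\in U$ and $r_j,\eta_j\to0^+$. Define the following functions of $\zeta$, evaluating the right sides at $e_{x_j}(r_j\zeta)$:
$$\lambda_j=\lambda/\eta_j,\quad p_j=r_jp,\quad k_j=r_j^2\eta_jk,\quad v_j=r_j^3\eta_j^2v,\quad I_j=r_j^4\eta_j^2I.$$
Suppose the $\lambda_j$ are locally uniformly bounded. By Lemma 4, if $X$ is a word of length $\nu$ in $L,\bar L$, then $r_j^\nu\eta_j^{-1}X\lambda$ differs by $o(1)$ from the corresponding derivative of $\lambda_j$.

The functions $p_j,k_j,v_j$ are polynomials in these quantities and in $\eta_j/\lambda$, with uniformly smooth coefficients. So where $1/\lambda_j$ is bounded, applying $\partial_\zeta$ to them instead of $r_jL$ causes an error $O(\eta_j^{1/2-\epsilon})$, and likewise for $r_j\bar L$. Therefore, on compact sets where $1/\lambda_j,p_j,k_j,v_j$ are bounded, the definitions and (2) give
$$\begin{gathered}\partial_\zeta\log\lambda_j=p_j+o(1),\qquad \partial_{\bar\zeta}p_j=\lambda_jk_j+o(1),\qquad \partial_{\bar\zeta}k_j=\lambda_jv_j+o(1),\\ \partial_{\bar\zeta}v_j=o(1),\qquad \partial_\zeta v_j+p_jv_j-\tfrac12k_j^2=I_j+o(1).\end{gathered}\tag{4}$$

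**Lemma 5.** *Let $P$ be a smooth real function on $\mathbb C$. If $\lambda_j\to P_{\zeta\bar\zeta}$ locally uniformly, then $\{\operatorname{Re}\omega>P\}$ is a limit of $D$.*

*Proof.* Put $\delta_j=\eta_jr_j^2$ and $c_j=c(x_j)$. By (3), $b(\cdot,0)/\delta_j$ converges to a smooth function $b_\infty$ with
$$\partial_\zeta\bar b_\infty-\partial_{\bar\zeta}b_\infty=-2iP_{\zeta\bar\zeta}.$$
Hence $b_\infty=iP_\zeta+g_\zeta$ for some real function $g$. The equation $\bar Lw=0$ gives
$$\partial_{\bar\zeta}w(\zeta,0)=-\bar b\,w_s=c_j\delta_j\big(\partial_{\bar\zeta}(iP-g)+o(1)\big).$$
On any fixed disc, the Cauchy transform therefore gives holomorphic functions $h_j$ with
$$w(\zeta,0)=h_j+c_j\delta_j(iP-g+o(1)).$$

Put $\Psi_j(\zeta,\omega)=(z(x_j)+r_j\zeta,\ h_j(\zeta)+ic_j\delta_j\omega)$. This point is obtained from the boundary point $e_{x_j}(r_j\zeta)$ by adding $ic_j\delta_j(\omega-P-ig+o(1))$ to $w$. At $x_j$ we have $d\rho(0,c_j)=0$ and $d\rho(0,ic_j)=-|c_j|^2$. Thus $\rho\circ\Psi_j/(|c_j|^2\delta_j)\to P-\operatorname{Re}\omega$. ∎

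### 3.4. The Levi form varies slowly

**Lemma 6.** *Let $\epsilon>0$. If $x\in U$ and $\lambda(x)>0$ is small enough, then $\lambda(e_x(\zeta))\le2\lambda(x)$ for $|\zeta|\le\lambda(x)^\epsilon$.*

*Proof.* Otherwise there are points $x_j$ with $\eta_j=\lambda(x_j)\to0$ and radii $r_j\le\eta_j^\epsilon$ such that $\max_{|\zeta|\le1}\lambda_j=2$. Note that $\lambda_j(0)=1$. The derivatives of $\lambda_j$ of order greater than $1/\epsilon$ tend to zero. So a subsequence converges in $C^\infty_{\rm loc}$ to a nonconstant polynomial $\lambda_\infty\ge0$.

By (4), the function $\mu=\lambda_\infty$ satisfies
$$\partial_{\bar\zeta}v=0,\quad\text{where}\quad v=\mu^{-1}\partial_{\bar\zeta}k,\quad k=\mu^{-1}\partial_\zeta\partial_{\bar\zeta}\log\mu .$$
This equation is invariant under dilations and under multiplication of $\mu$ by constants. So it also holds when $\mu$ is the top homogeneous part of $\lambda_\infty$, of degree $2d>0$.

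For this $\mu$, the function $v$ is rational, holomorphic and homogeneous, so $v=a\zeta^{-4d-3}$. The function $k_{\zeta\bar\zeta}=a\,\partial_\zeta(\mu\zeta^{-4d-3})$ is real and has only negative angular frequencies. Hence $a=0$. Then $k$ is constant, and $k=0$ by homogeneity. So $\zeta\mu_\zeta/\mu$ is constant, and $\mu$ is a positive multiple of $|\zeta|^{2d}$.

Choose a real polynomial $P$ with $P_{\zeta\bar\zeta}=\lambda_\infty$ whose top part is a positive multiple of $|\zeta|^{2d+2}$. By Lemma 5, $\{\operatorname{Re}\omega>P\}$ is a limit of $D$. Suitable dilates of it converge to $\Omega_{d+1}$, contrary to our assumption. ∎

### 3.5. An approximate conservation law

Put $N=|L\sigma|+|\lambda k|^{1/2}+|\lambda^2v|^{1/3}$.

**Lemma 7.** *On $U\cap S$ we have $N\le C_\epsilon\lambda^{-\epsilon}$ for every $\epsilon>0$, and*
$$|LI|+|\bar LI|\le C|I|+C\lambda^{-8/5}. \tag{5}$$

*Proof.* Let $\mathcal S^a$ be the space of smooth functions $g$ on $U\cap S$ with $Xg=O(\lambda^{a-\epsilon})$ for every $\epsilon>0$ and every word $X$ in $L,\bar L$, including the empty word. Let
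$$\mathcal T^a=\{g\in\mathcal S^a: Tg\in\mathcal S^{a-1/2}\}.$$
Both families are stable under $L$ and $\bar L$, because $[T,L]=\alpha T$. In both families the exponents add under multiplication. Functions smooth near $\overline U$ lie in $\mathcal T^0$.

By Lemma 6 we may apply Lemma 4 with $\eta=\lambda(x)$, $r=\eta^\epsilon$ and $R=1$. Since $\epsilon$ is arbitrary, $\lambda\in\mathcal T^1$, and therefore $\lambda^{-1}\in\mathcal T^{-1}$. It follows that $p\in\mathcal T^0$, $k\in\mathcal T^{-1}$ and $v\in\mathcal T^{-2}$. This proves the bound on $N$.

Write $k=k'+ik''$ with $k',k''$ real. By (2), $k''\in\mathcal S^{-1/2}$ and $(\bar L+2\bar\alpha)I\in\mathcal S^{-3/2}$.

Put $\nabla=L+\alpha$, so that $I=\lambda^{-1}\nabla\bar\nabla k-\frac12k^2$. By (1), $[\nabla,\bar\nabla]g=-2iT(\lambda g)$. Hence
$$\operatorname{Im}I=-\lambda^{-1}T(\lambda k')+\lambda^{-1}\operatorname{Re}(\nabla\bar\nabla k'')-k'k''\in\mathcal S^{-3/2}.$$
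Since $LI=\overline{\bar LI}+2iL(\operatorname{Im}I)$, we obtain (5). ∎

The natural size of $I$ is $\lambda^{-2}$. What matters in (5) is that $8/5<2$.

### 3.6. Choice of base points

Let $t_j$ be the first time at which $\sigma\circ\gamma=-j$. Then $t_{j+1}-t_j\to0$. Apply the mean value theorem on the final subinterval of $[t_j,t_{j+1}]$ on which $\sigma\le-j$. We obtain points $y^j$ on $\gamma$ such that:

- $N(y^j)\to\infty$;
- $\sigma(y^j)\le-j$;
- $\sigma\ge-j-1$ on $\gamma$ up to $y^j$.

Fix $R$, take $j$ large, and put $y_0=y^j$. Given $y_i$, let $\varrho\le R/N(y_i)$ be the supremum of the radii for which the disc $e_{y_i}(\{|\zeta|<\varrho\})$ lies in $S$ and satisfies $N\le2N(y_i)$. Integration along rays gives $|\sigma-\sigma(y_i)|\le4R$ on this disc, so its closure lies in $S$.

If $\varrho=R/N(y_i)$, stop. Otherwise the closed disc contains a point $y_{i+1}$ with $N(y_{i+1})=2N(y_i)$, and we continue. The total length of these moves is at most $2R/N(y^j)$, so we remain in $U$.

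By Lemma 7, for every $\epsilon>0$,
$$2^i\le N(y_i)\le C_\epsilon e^{\epsilon(j+1+4Ri)}.$$
So the process stops after $o(j)$ steps. Call the last point $x_j$, and put $r_j=1/N(x_j)$ and $\eta_j=\lambda(x_j)=e^{-j+o(j)}$.

Each point $e_{x_j}(r_j\zeta)$ with $|\zeta|\le R$ is joined to $\gamma(0)$ by a horizontal path of bounded length on which $\lambda\ge e^{-j-o(j)}$. By (5) and Gronwall's inequality, $|I|\le e^{8j/5+o(j)}$ at such points. Hence $I_j\to0$ on $|\zeta|\le R$.

Now let $R\to\infty$ and take a diagonal sequence. Then $r_j,\eta_j\to0$. On each compact subset of $\mathbb C$ we have $I_j\to0$ and, for large $j$,
$$r_jN\le2,\qquad |\log\lambda_j|\le4|\zeta|.$$
Also $r_jN=1$ at $\zeta=0$.

### 3.7. The limit

The functions $\log\lambda_j,p_j,k_j,v_j$ are locally bounded. By (4), so are their $\bar\zeta$-derivatives. By the Cauchy–Pompeiu formula they are equicontinuous, so a subsequence converges locally uniformly.

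We denote the limits again by $\lambda>0,p,k,v$. They satisfy
$$p=\partial_\zeta\log\lambda,\quad p_{\bar\zeta}=\lambda k,\quad k_{\bar\zeta}=\lambda v,\quad v_{\bar\zeta}=0,\quad (\lambda v)_\zeta=\tfrac12\lambda k^2$$
on $\mathbb C$, and are smooth by elliptic regularity. In particular $k$ is real. Moreover $|p|\le2$, and $|p|+|\lambda k|^{1/2}+|\lambda^2v|^{1/3}=1$ at the origin.

We have $\partial_\zeta(\lambda|v|^2)=\frac12\lambda k^2\bar v=\frac12k^2k_\zeta$. So
$$6\lambda|v|^2=k^3-k_0^3$$
for a real constant $k_0$.

Suppose $v\not\equiv0$. Off the discrete zero set of $v$ we have $k>k_0$, and we can define
$$h=-\int_k^\infty\frac{6\,d\tau}{\tau^3-k_0^3}<0 .$$
Then $h_\zeta=1/v$, so $h$ is harmonic there. It extends to a negative subharmonic function on $\mathbb C$, and is therefore constant. This contradicts $h_\zeta=1/v$.

Thus $v=0$, and then $k=0$. So $p$ is a bounded entire function, hence a constant of modulus one. Consequently $\lambda=|e^{p\zeta}|^2=\lambda_{\zeta\bar\zeta}$.

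By Lemma 5 and a linear change of $\zeta$, the domain $\{\operatorname{Re}\omega>e^{-a\operatorname{Re}\zeta}\}$ is a limit of $D$ for every $a>0$. Letting $a\to\infty$ shows that $\Omega_\infty$ is a limit of $D$. ∎

## 4. Finite type: proof of Theorem C(b)

Let $0\in W$ be of finite D'Angelo type. Use coordinates $Z=(z,w)\in\mathbb C^{n-1}\times\mathbb C$ with $\rho_w(0)\ne0$. Put $m=n+1$ and
$$H(u)=\begin{pmatrix}u&u_{\bar b}\\u_a&u_{a\bar b}\end{pmatrix},\qquad J(u)=(-1)^n\det H(u),\qquad\lambda=J(-\rho).$$
On $M$, the function $\lambda$ is a positive multiple of the Levi determinant.

Let $\mathcal R=\mathbb C[[Z]]$, with maximal ideal $\mathfrak m$. The ring of Taylor series at $0$ of smooth functions on $M$ is
$$\mathcal O=\mathbb C[[Z,\bar Z]]/(\rho)=\mathcal R[[\bar z]].$$
In the variables $(Z,\bar z)$, the tangential $(0,1)$ fields are spanned by the $\partial/\partial\bar z_i$. The elements of $\operatorname{Frac}\mathcal O$ that they annihilate form the field $\operatorname{Frac}\mathcal R$. Primes of $\mathcal R$ remain prime in $\mathcal O$, and so do their conjugates.

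### 4.1. Two consequences of finite type

**Lemma 8.** *(i) The Taylor series of $\lambda$ in $\mathcal O$ is nonzero.*

*(ii) If $0\ne g\in\mathcal R$, then no prime of $\mathcal R$ divides $\bar g$ in $\mathcal O$.*

*Proof.* Statement (i) appears in [Ni]. We give a short proof from Catlin's theorem [Ca, Theorem 9.2]. That theorem provides $\epsilon\in(0,1)$ and a neighbourhood of $0$ with the following property. For each small $\delta$, the part of the strip $\{-\delta<\rho<0\}$ in this neighbourhood carries a smooth function $\psi$ with $|\psi|\le1$ and complex Hessian at least $\delta^{-\epsilon}$.

After translating and mollifying at a scale comparable to $\delta$, we may assume that these bounds hold along $M$ near $0$, and that $|d\psi|\le C/\delta$. The restriction to $M$ of $\phi=\psi-\frac12\delta^{-\epsilon}|Z|^2$ has a local maximum at a point $x$ with $|x|\le2\delta^{\epsilon/2}$.

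At $x$ we have $d\phi=\kappa\,d\rho$ with $|\kappa|\le C/\delta$, and the Hessian of $\phi-\kappa\rho$ is nonpositive on $T_xM$. So all Levi eigenvalues at $x$ are at least $\delta/C$, and $\lambda(x)\ge\delta^{n-1}/C$. Thus $\lambda|_M$ is not flat at $0$.

If (ii) fails, there are primes $h,g_1\in\mathcal R$ with $h\mathcal O=\bar g_1\mathcal O$. This ideal is stable under the tangential $(0,1)$ and $(1,0)$ fields, hence under their iterated brackets. At a point of finite type these span the complexified tangent space. So the ideal is stable under all partial derivatives, which is impossible for a nonzero proper ideal. ∎

### 4.2. A formal map to the sphere

**Proposition 9.** *There are a formal map $F=(\Phi,F_n)\in\mathcal R^{n-1}\times\mathcal R$ with $F(0)=0$ and a real unit $A\in\mathbb C[[Z,\bar Z]]$ such that*
$$|\Phi|^2-\operatorname{Re}F_n=A\rho. \tag{6}$$
*The map $F$ is finite, $dF_n(0)\ne0$, and $\det F'(0)=0$.*

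*Proof.* **Step 1: a flat connection with poles.** Near a point of $S$, extend a CR diffeomorphism $E$ to the sphere holomorphically to the side of $D$. Define the row vector $e=(\det E')^{-1/m}(1,E)$, and let $\mathsf E$ be the matrix with rows $e,\partial_1e,\dots,\partial_ne$. Put $\mathbb J=\operatorname{diag}(1,-1,\dots,-1)$ and $u=e\mathbb Je^*$. Then
$$\det\mathsf E=1,\qquad H:=H(u)=\mathsf E\mathbb J\mathsf E^*,\qquad J(u)=1.$$

The matrices $\Pi_a=(\partial_aH)H^{-1}=(\partial_a\mathsf E)\mathsf E^{-1}$ are holomorphic. With indices running from $0$ to $n$, the top row of $\Pi_a$ is the $a$-th unit vector. The form $\Theta=\sum\Pi_a\,dZ_a$ satisfies
$$d\Theta=\Theta\wedge\Theta,\qquad dH=\Theta H+H\Theta^*. \tag{7}$$

By Fefferman's algorithm [Fe], the equation $J(u)=1$ forces $u=u_3+O(\rho^4)$, where
$$u_1=-\lambda^{-1/m}\rho,\qquad u_\nu=u_{\nu-1}\Big(1+\frac{1-J(u_{\nu-1})}{\nu(n+2-\nu)}\Big)\quad(\nu=2,3).$$
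So on $S$ the matrices $H_0=\lambda^{1/m}H$, $H_0^{-1}$ and $\Pi_a$ do not depend on $E$. Each of their entries is a function smooth on $M$ near $0$, divided by a power of $\lambda$.

By Lemma 8(i), these entries have Taylor expansions in $\operatorname{Frac}\mathcal O$. Differential identities valid on $S$ pass to the expansions, because after multiplication by a high power of $\lambda$ they hold on all of $M$ near $0$. From now on we work with the expansions. Since $\Pi_a$ is CR, its entries lie in $\operatorname{Frac}\mathcal R$.

**Step 2: meromorphic solutions.** Let $\mathcal O'\subset\operatorname{Frac}\mathcal O$ be the ring of fractions whose denominators are divisible by no prime of $\mathcal R$. It is stable under the derivations $\partial_a=\partial/\partial Z_a$, taken at fixed $\bar z$. Also $\mathcal O'\cap\operatorname{Frac}\mathcal R=\mathcal R$. By Lemma 8(ii), the entries of $\Pi_a^*$ lie in $\mathcal O'$.

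Write $\lambda=g\lambda'$ with $g\in\mathcal R$ and $\lambda'$ a unit of $\mathcal O'$. Define
$$\mathcal E=(\operatorname{Frac}\mathcal R)^m\cap H_0(\mathcal O')^m,\qquad \nabla_a=\partial_a-\Pi_a-\frac{\partial_ag}{mg}.$$
Choose $0\ne d\in\mathcal R$ such that $d\cdot H_0^{\pm1}$ have entries in $\mathcal O'$. Then $d\,\mathcal R^m\subset\mathcal E\subset d^{-1}\mathcal R^m$. So $\mathcal E$ is a finitely generated $\mathcal R$-module of rank $m$.

By (7), the $\nabla_a$ commute, and
$$\nabla_a(H_0y)=H_0\Big(\partial_ay+\sum_b(\partial_a\bar Z_b)\Pi_b^*y+\frac{\partial_a\lambda'}{m\lambda'}\,y\Big).$$
Hence they preserve $\mathcal E$. A finitely generated $\mathbb C[[Z]]$-module with an integrable connection has a basis of horizontal elements [Ka, Proposition 8.9]. Let $G\in GL_m(\operatorname{Frac}\mathcal R)$ have such a basis as its columns.

By (7), the Hermitian matrix $Q=G^{-1}H_0(G^*)^{-1}$ satisfies
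$$dQ=\tfrac1m\,d\log\big(\lambda/(g\bar g)\big)\,Q.$$
Therefore $H_0=\mu\,GQ_0G^*$, with $\mu\in\operatorname{Frac}\mathcal O$ real and $Q_0$ a constant Hermitian matrix.

We claim that one of $\pm Q_0$ has signature $(1,n)$. Restrict to a generic ray $x(s)$, $s>0$, from $0$ in local coordinates on $M$. For small $s$, the actual matrix $H_0(x(s))$ has signature $(1,n)$, and its inverse is $O(s^{-C})$. It agrees with $\mu GQ_0G^*$ up to $O(s^{C+1})$ once the Laurent series of $\mu$ and $G$ are replaced by long enough truncations. The claim follows.

Let $f$ be the top row of $G$. The top left entry of $H_0$ vanishes, so $fQ_0f^*=0$. The other rows of $G$ equal $\partial_af$ modulo $f$, so $\det(f,\partial_1f,\dots,\partial_nf)\ne0$. Both properties survive multiplication of $f$ by a nonzero element of $\operatorname{Frac}\mathcal R$. We may thus assume that the entries of $f$ lie in $\mathcal R$ and have no common factor. Then
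$$fQ_0f^*=A_1\rho\quad\text{in }\mathbb C[[Z,\bar Z]].$$

**Step 3: $f(0)\ne0$.** This step is a formal counterpart of theorems of Cima–Suffridge [CS] and Chiappari [Ch].

Let $\mathfrak a\subset\mathcal R$ be the ideal generated by the entries of $f$. Since $\rho_{\bar w}(0)\neq0$, the series $\rho$ is not a zero divisor in $(\mathcal R/\mathfrak a)[[\bar Z]]$. Hence $A_1\in\mathfrak a[[\bar Z]]$, and by conjugation $A_1\in\bar{\mathfrak a}[[Z]]$. As $\rho(0)=0$,
$$fQ_0f^*\in(\mathfrak{ma})[[\bar Z]]+(\overline{\mathfrak{ma}})[[Z]]. \tag{8}$$

Let $\ell$ be a linear functional on $\mathfrak a/\mathfrak{ma}$. By the Artin–Rees lemma, it extends to a functional on $\mathcal R$ that kills $\mathfrak{ma}+\mathfrak m^\nu$ for some $\nu$. Applying $\ell\otimes\bar\ell$ to (8) gives $\ell(f)Q_0\ell(f)^*=0$.

Thus $\ell\mapsto\ell(f)$ embeds the dual of $\mathfrak a/\mathfrak{ma}$ as a null subspace for $Q_0$. Such a subspace has dimension at most one. By Nakayama's lemma, $\mathfrak a$ is principal. Since the entries of $f$ have no common factor, $\mathfrak a=\mathcal R$.

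**Step 4: conclusion.** Make a constant linear change so that $f(0)=(1,0,\dots,0)$ and the Hermitian form is
$$\pm\big(|f_1|^2+\dots+|f_{n-1}|^2-\operatorname{Re}(f_n\bar f_0)\big).$$
Then $F=(f_1,\dots,f_n)/f_0$ satisfies (6) for some real series $A$, and $\det F'\not\equiv0$.

Differentiating (6) gives, in $\mathcal O$,
$$\sum_i\bar\Phi_i\,\partial_a\Phi_i-\tfrac12\partial_aF_n=A\rho_{Z_a}.$$
So $A$ divides $\det F'$ in $\mathcal O$. Being real, it also divides $\overline{\det F'}$. By Lemma 8(ii), $A$ is a unit. The same identity then gives $dF_n(0)\ne0$.

If $F'(0)$ were invertible, (6) would make the Levi form nondegenerate at $0$. If $F$ were not finite, it would vanish on a nonconstant formal curve. Then $\rho$ would vanish on that curve too, contradicting finite type. ∎

### 4.3. An arc of corank one branch points

**Lemma 10.** *There is a formal arc $x(s)\in s\,\mathbb C[[s]]^n$, with $s$ a real variable, such that $\rho(x(s))=0$ and $F'(x(s))$ has rank exactly $n-1$ over $\mathbb C((s))$.*

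*Proof.* Let $h$ be a prime factor of $\det F'$, and put $\mathcal B=\mathcal R/(h)$. Since $F$ is finite, $\mathcal B$ is finite over $\mathbb C[[y]]$ via $y=F$. The kernel of $\mathbb C[[y]]\to\mathcal B$ is a principal prime ideal.

In generic linear coordinates $(\xi,\eta)\in\mathbb C^{n-1}\times\mathbb C$ on $y$-space, this ideal is generated by a Weierstrass polynomial
$$\eta^\nu+a_1(\xi)\eta^{\nu-1}+\dots+a_\nu(\xi),\qquad\operatorname{ord}a_i\ge i. \tag{9}$$
Thus $\mathcal B$ is a finite extension of $\mathbb C[[\xi]]$.

Let $\mathbb K$ be the algebraic closure of $\mathbb C(\theta_2,\dots,\theta_{n-1})$. Embed $\mathbb C[[\xi]]$ in $\mathbb K[[t]]$ by $\xi=t(1,\theta_2,\dots,\theta_{n-1})$. By the Newton–Puiseux theorem, this extends to a local embedding $\mathcal B\to\mathbb K[[t^{1/e}]]$ for some $e$. Let $Z(t)$ be the image of $Z$. By (9),
$$F(Z(t))=t\,\mathbf c+o(t),\qquad \mathbf c\in\mathbb K^n.$$

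Consider the $n-1$ vectors $\partial_tF(Z(t))$ and $t^{-1}\partial_{\theta_i}F(Z(t))$. By the chain rule they lie in the image of the singular matrix $F'(Z(t))$. Their values at $t=0$ are $\mathbf c$ and $\partial_{\theta_i}\mathbf c$. These are linearly independent, as their $\xi$-components show.

Hence $F'(Z(t))$ has rank $n-1$, and each of its columns is a combination of these vectors with coefficients in $\mathbb K[[t^{1/e}]]$. So the columns of $F'(0)$ lie in the span of $\mathbf c$ and the $\partial_{\theta_i}\mathbf c$. Since $dF_n(0)\ne0$, the last component $\mathbf c_n$ is nonzero.

Consider the $\mathbb C$-subalgebra of $\mathbb K$ generated by the coefficients of $Z(t)$, by $1/\mathbf c_n$, and by the inverse of the leading coefficient of a nonzero $(n-1)$-minor of $F'(Z(t))$. It is countably generated. Since $\mathbb C$ is uncountable, it has a $\mathbb C$-algebra homomorphism to $\mathbb C$.

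Apply this homomorphism to the coefficients of $Z(t)$, and put $\tau=t^{1/e}$. We get a formal complex curve $\Gamma(\tau)$ through $0$ along which $F'$ has rank $n-1$ and
$$\Phi=O(\tau^e),\qquad F_n=a\tau^e+O(\tau^{e+1}),\quad a\ne0.$$
For $\tau=s\exp(i\vartheta)$, the equation $\operatorname{Re}F_n=|\Phi|^2$ becomes $\operatorname{Re}(a\exp(ie\vartheta))+O(s)=0$. The formal implicit function theorem gives a real solution $\vartheta(s)$. Take $x(s)=\Gamma(s\exp(i\vartheta(s)))$. ∎

### 4.4. Scaling along the arc

Work over $\Bbbk=\mathbb C((s))$, with conjugation fixing $s$, and write $x=x(s)$. Define power series in $Y$ by
$$y=\Phi(x+Y)-\Phi(x),\qquad \omega=F_n(x+Y)-F_n(x)-2\langle y,\Phi(x)\rangle .$$
By (6),
$$(A\rho)(x+Y)=|y|^2-\operatorname{Re}\omega.$$

At $Y=0$ we have $d\omega\ne0$, and $dy$ has rank $n-2$ on $\ker d\omega$. Gram–Schmidt works over $\Bbbk$, because sums of squares in $\mathbb R((s))$ are squares. So after a unitary change of $y$ we may assume that $dy_1=0$ on $\ker d\omega$. Then $\zeta'=(y_2,\dots,y_{n-1})$ and $\omega$, together with a suitable linear function $\zeta_1$ of $Y$, are formal coordinates over $\Bbbk$.

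The series $y_1(\zeta_1,0,0)$ is not zero. Otherwise $F(x+Y)$ would be constant along the $\zeta_1$-axis. Each $Z_a$ is integral over $\mathbb C[[F]]$, so along this axis $x_a+Y_a$ would be algebraic over $\Bbbk$, hence constant. That is absurd.

Thus $y_1(\zeta_1,0,0)=a\zeta_1^l+\cdots$, with $0\ne a\in\Bbbk$ and $2\le l<\infty$. Give $\zeta_1,\zeta',\omega$ the weights $1/(2l),\ 1/2,\ 1$. Then $y_1=a\zeta_1^l$ modulo terms of weight greater than $1/2$, and so
$$\rho(x+Y(\zeta,\omega))=A(x)^{-1}\big(|a|^2|\zeta_1|^{2l}+|\zeta'|^2-\operatorname{Re}\omega\big)+(\text{terms of weight}>1). \tag{10}$$
This remains true when $Y(\zeta,\omega)$ is truncated at degree $2l$.

By Borel's theorem, choose functions of small $s>0$ whose asymptotic expansions are $x$, $a$ and the finitely many coefficients of the truncated $Y$. This gives actual points $x(s)$ and polynomial maps $Y_s$. For some $C$, the map $Y_s$ is injective on the ball of radius $s^C$. On that ball, the derivatives of $\rho(x(s)+Y_s)$ up to order $2l+3$ are $O(s^{-C})$.

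The Taylor coefficients of $\rho(x(s)+Y_s)$ at the origin have the asymptotic expansions given by (10). In particular, those of weight less than $1$ are $O(s^\infty)$.

Put $\delta=s^\nu$ with $\nu$ large, and define
$$\Psi_s(\zeta,\omega)=x(s)+Y_s\big(\delta^{1/(2l)}|a(s)|^{-1/l}\zeta_1,\ \delta^{1/2}\zeta',\ \delta\omega\big).$$
These maps are injective on any fixed ball when $s$ is small. In $\delta^{-1}\rho\circ\Psi_s$, the terms of weight less than $1$ contribute $O(s^\infty)$. The terms of weight greater than $1$ and the Taylor remainder beyond degree $2l$ contribute $O(s^{-C'}\delta^{1/(2l)})$, with $C'$ independent of $\nu$. Hence, for large $\nu$,
$$\delta^{-1}\rho\circ\Psi_s\longrightarrow A(0)^{-1}\big(|\zeta_1|^{2l}+|\zeta'|^2-\operatorname{Re}\omega\big)\quad\text{in }C^2_{\rm loc}\text{ as }s\to0 .$$
Pseudoconvexity passes to this limit, so $A(0)>0$. Therefore $\Omega_l$ is a limit of $D$.

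This completes the proof of Theorem C, and hence of Theorems A and B. ∎

## References

[Bł] Z. Błocki, *The Bergman metric and the pluricomplex Green function*, Trans. Amer. Math. Soc. 357 (2005).

[Ca] D. Catlin, *Subelliptic estimates for the $\bar\partial$-Neumann problem on pseudoconvex domains*, Ann. of Math. 126 (1987).

[Ch] S. Chiappari, *Holomorphic extension of proper meromorphic mappings*, Michigan Math. J. 38 (1991).

[CS] J. Cima and T. Suffridge, *Boundary behavior of rational proper maps*, Duke Math. J. 60 (1990).

[DF] H. Donnelly and C. Fefferman, *$L^2$-cohomology and index theorem for the Bergman metric*, Ann. of Math. 118 (1983).

[EG] P. Ebenfelt and S. Ganguly, *Rigidity of extremal and cscK Bergman metrics on pseudoconvex domains*, arXiv:2610.04590.

[En] M. Engliš, *Pseudolocal estimates for $\bar\partial$ on general pseudoconvex domains*, Indiana Univ. Math. J. 50 (2001).

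[Fe] C. Fefferman, *Monge–Ampère equations, the Bergman kernel, and geometry of pseudoconvex domains*, Ann. of Math. 103 (1976).

[FW] S. Fu and B. Wong, *On strictly pseudoconvex domains with Kähler–Einstein Bergman metrics*, Math. Res. Lett. 4 (1997).

[HHL] C.-Y. Hsiao, X. Huang and X. Li, *Localization of Bergman kernels and the Cheng–Yau conjecture on real analytic pseudoconvex domains*, arXiv:2604.05542.

[HX] X. Huang and M. Xiao, *Bergman–Einstein metrics, a generalization of Kerner's theorem and Stein spaces with spherical boundaries*, J. reine angew. Math. 770 (2021).

[J] R. S. Jaiswal, *On the Bergman metric near exponentially flat infinite type boundary points*, arXiv:2607.24444.

[Ka] N. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS 39 (1970).

[Ni] A. Nicoara, *Effective vanishing order of the Levi determinant*, arXiv:1102.0356.

[NS] S. Nemirovski and R. Shafikov, *Conjectures of Cheng and Ramadanov*, Russian Math. Surveys 61 (2006).

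[SX] N. Savale and M. Xiao, *Kähler–Einstein Bergman metrics on pseudoconvex domains of dimension two*, arXiv:2309.10595.

[Y] Y. Yuan, *Yau's conjecture on smooth Reinhardt domains*, arXiv:2608.23089.
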